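\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{clm}[lem]{Claim}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tp}{^{\top}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}

\title{Constructing Exact Minimum Spanning Trees\\ with Few Local Inspections on Average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected weighted graph with $n$ vertices and $m$ edges. How much of $G$ must be inspected in order to tell whether a given edge lies in its minimum spanning tree? For the worst edge the answer is a constant fraction of $G$. Local algorithms have therefore either settled for subgraphs with $(1+\eps)n$ edges or made strong assumptions on $G$. We show that hard edges are rare in every graph and for every choice of weights. Specifically:
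\begin{itemize}
\item We give a randomized algorithm that decides membership in the \emph{exact} minimum spanning tree, never errs, and makes $\tO(\sqrt n)$ expected queries on average over the edges. It uses no preprocessing and assumes nothing about the degrees, the expansion or the weights. Moreover, for every $k\le n$, all but $k$ edges can be decided with $m^{1+o(1)}/\sqrt k$ queries each.
\item We prove lower bounds of $\Omega(\sqrt n)$ and $\Omega(m/\sqrt k)$ for these two tasks, the latter for $k\le n/1000$. They hold for both sparse and dense graphs, with only three distinct weights.
\end{itemize}
The main tool is a lemma on intersections of random walks in a graph that grows in an adversarial order.
\end{abstract}

\section{Introduction}

An edge belongs to the minimum spanning tree (MST) of a graph exactly when its endpoints are not joined by a path of lighter edges. Kruskal's algorithm~\cite{Kruskal} checks this condition efficiently because it handles the edges in order and remembers what it has done. A \emph{local} algorithm is handed a single edge and remembers nothing. It has to reach its decision by querying the incidence lists of the graph, and we would like it to make few queries.

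Some edges defeat any such algorithm. The heaviest edge of a cycle cannot be rejected before the whole cycle has been seen. For this reason Levi, Ron and Rubinfeld~\cite{LRR14,LRR20} proposed to ask only for a connected spanning subgraph with $(1+\eps)n$ edges, and proved that even this takes $\Omega(\sqrt n)$ queries in unweighted graphs of bounded degree. Levi, Moshkovitz, Ron, Rubinfeld and Shapira~\cite{LMRRS} showed that a local version of Kruskal's algorithm solves the relaxed problem with a constant number of queries when all subgraphs have poor expansion. They asked whether $O(\sqrt n)$ queries suffice for all bounded-degree graphs. The best published bound is $\tO(n^{2/3})$, due to Lenzen and Levi~\cite{LL}. For weighted graphs much less is known: there are approximation algorithms for minor-free graphs~\cite{LRR14,LS}, and an exact algorithm for strong expanders with small random weights~\cite{PW}.

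Observe, however, that the cycle is easy on average. If we explore the lighter edges from both endpoints in parallel and stop when one side is exhausted, then an average edge of the cycle costs only $O(\log n)$ queries. So the example leaves the original question open. How many edges of a weighted graph can be hard, and how hard can they be? Our main result answers this for all graphs.

\begin{thm}[{\bf Informal Statement}]\label{thm:informal}
The following hold for connected graphs with $n$ vertices, $m$ edges and arbitrary weights.
\begin{itemize}
\item Membership in the exact MST can be decided, without error, using $\tO(\sqrt n)$ queries on average over the edges. For every $k\le n$, all but $k$ edges can be decided with $m^{1+o(1)}/\sqrt k$ queries each.
\item The first bound is optimal up to a polylogarithmic factor. For $k\le n/1000$, the second is optimal up to the factor $m^{o(1)}$.
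\end{itemize}
\end{thm}

The precise statements are Theorems~\ref{thm:exact} and~\ref{thm:tradeoff} for the first item and Theorem~\ref{thm:lower} for the second. The graph and the weights are worst-case. Averages are taken only over the given edge and the coins of the algorithm.

Accepting the undecided edges gives a bound that holds for every edge. In graphs of average degree $d$ we get local access, with $\tO(d\sqrt n/\eps)$ queries, to a subgraph that has fewer than $(1+\eps)n$ edges and \emph{contains the MST} (Corollary~\ref{cor:lssg}). The special case of equal weights, bounded degree and constant $\eps$ answers the question of~\cite{LMRRS} up to logarithmic factors. For bounded degree, the bound $m/\sqrt k$ also shows that the two known obstacles, the cycle ($k=1$) and the random regular graph ($k=\Theta(n)$), are the two ends of a single trade-off.

We make two comments on where the difficulty lies. First, it is easy to be right on \emph{most} edges if errors are allowed. In the spirit of~\cite{CRT}, one rejects an edge whenever both endpoints lie in large components of lighter edges. But the few mistakes of this rule disconnect the graph. An algorithm that never errs has to find an actual lighter path for each edge that it rejects. Second, each edge $e$ must be handled in a different graph, the one formed by the edges lighter than $e$, and $e$ is not a random edge of that graph. Statements about a typical edge of one fixed graph therefore do not suffice.

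\subsection{Related work}

\subsubsection{Local algorithms for spanning subgraphs}
We work in the model of local computation algorithms of Rubinfeld et al.~\cite{RTVX} and Alon et al.~\cite{ARVX}. Averaging the cost over the queried item is familiar from the analysis of greedy independent sets by Yoshida, Yamamoto and Ito~\cite{YYI}, where the order is random. Here the order is dictated by the weights.

For unweighted graphs, Parter et al.~\cite{PRVY} and Arviv et al.~\cite{ACLP} developed the approach of~\cite{LL} into local algorithms for spanners. Levi, Medina and Tubul~\cite{LMT} obtained sparse spanning subgraphs of bounded-degree expanders and clusterable graphs with $\tO(\sqrt n)$ queries.

The work closest to ours is that of Peng and Wang~\cite{PW}. They construct exact spanning trees of bounded-degree expanders with $\tO(\sqrt n)$ queries. They also construct the exact MST with $\tO(\sqrt n\,d^2)$ queries in $d$-regular graphs with second eigenvalue $o(d)$ and independent uniform weights from a range of size $o(\log n)$. Their bounds hold for every edge, and they show that no sublinear bound of that kind is possible for adversarial weights, even on expanders.

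\subsubsection{Sublinear-time algorithms and random walks}
Chazelle, Rubinfeld and Trevisan~\cite{CRT} estimate the weight of the MST in sublinear time without identifying its edges. Finding cycles through collisions among $\tO(\sqrt n)$ random walks goes back to the bipartiteness tester of Goldreich and Ron~\cite{GR}; see also~\cite{CGRSSS,KSS}. These testers need one witness anywhere in the graph, whereas we need a witness for almost every edge outside the tree.

\subsubsection{Potential functions and hopsets}
We count hard edges by showing that each of them makes progress in a spectral potential. Arguments of this type appear in the cut-matching game~\cite{KRV,OSVV} and in online row sampling~\cite{CMP}. Our use of the Golden--Thompson inequality is the standard one from matrix multiplicative weights~\cite{AK}. The new ingredient is a measure on the vertices that is built during the analysis and removes the need for expansion.

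Our walks also use shortcuts. These are a variant of the emulator of Thorup and Zwick~\cite{TZ}, whose few-hop paths were analyzed by Huang and Pettie~\cite{HP} and by Elkin and Neiman~\cite{EN}. We need a version in which a shortcut can be found cheaply from \emph{both} ends and never disappears as edges are added.

\subsection{Organization}
Section~\ref{sec:prel} defines the problem. Section~\ref{sec:upper} proves the first item of Theorem~\ref{thm:informal} in three steps. We first show that in any growing graph, killed random walks from the endpoints of almost every new edge intersect, provided that these endpoints have small resistance (defined below). We then add shortcuts that make the resistance small in every large component. Finally, we simulate the walks with few queries. Section~\ref{sec:lower} proves the second item by hiding a random $3$-regular graph among many irrelevant edges.

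Logarithms are to base $2$, and $\tO(\cdot)$ hides a fixed power of $\log n$, which we have not tried to minimize. We assume that $n$ exceeds a suitable absolute constant.

\section{Preliminaries}\label{sec:prel}

The input is a simple connected graph $G=(V,E)$ with $V=\{1,\dots,n\}$, with $m$ edges and with real edge weights. A query asks either for the degree of a vertex $x$, or for the $i$-th neighbor of $x$ together with the weight of the edge leading to it. The incidence lists are in arbitrary order. The algorithm is given $n$, $m$, and an edge $e$ with its weight.

As in~\cite{LMRRS}, we break ties by the lexicographic order of the endpoints' ids, so that the MST is unique. Let $e_1,\dots,e_m$ be the edges from lightest to heaviest, and let $G_t=(V,\{e_1,\dots,e_t\})$ for $0\le t\le m$. An algorithm that is given $e_{t+1}$ does not know $t$, but it can tell whether an edge that it sees belongs to $G_t$.

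\begin{fact}\label{fact:kruskal}
The edge $e_{t+1}$ belongs to the MST if and only if its endpoints lie in different components of $G_t$.
\end{fact}

\begin{defn}
A \emph{$(k,q)$-local MST algorithm} answers YES, NO or UNDECIDED on each edge, so that:
\begin{enumerate}
\item[i.] For every outcome of its coins, it answers YES only on edges of the MST and NO only on other edges.
\item[ii.] The expected number of edges on which it answers UNDECIDED is at most $k$.
\item[iii.] It makes at most $q$ queries on each edge.
\end{enumerate}
An \emph{exact local MST algorithm} always gives the correct answer, YES or NO. Its \emph{average query complexity} on $G$ is its expected number of queries on a uniformly random edge of $G$.
\end{defn}

Since the MST is unique, different executions of an exact algorithm are consistent even if they use independent coins.

\section{Upper bound}\label{sec:upper}

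The following two theorems make up the first item of Theorem~\ref{thm:informal}.

\begin{thm}\label{thm:exact}
There is an exact local MST algorithm whose average query complexity is $\tO(\sqrt n)$ on every connected weighted graph with $n$ vertices.
\end{thm}

\begin{thm}\label{thm:tradeoff}
For every real $1\le k\le m$ there is a $(k,q)$-local MST algorithm with $q=\tO(m\sqrt n/k)$. If $k\le n$ then there is also one with
\[
q=\tO\Big(\frac{m}{\sqrt k}\Big)\cdot 2^{O\left(\sqrt{\log(n/k)\,\log\log n}\right)}\;.
\]
\end{thm}

\begin{cor}\label{cor:lssg}
Let $3/n\le\eps\le1$ and let $d=2m/n$. With $\tO(d\sqrt n/\eps)$ queries per edge one can provide access to a subgraph that always contains the MST and, with probability at least $2/3$, has fewer than $(1+\eps)n$ edges.
\end{cor}

The corollary follows by taking $k=\eps n/3$, using the same coins for all edges, accepting the undecided edges, and applying Markov's inequality. Throughout this section we put
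\[
h=10\log n\;.
\]

\subsection{Random walks in a growing graph}

Fix a function $\kappa:V\to(0,\infty)$, and let $F$ be a loopless multigraph on $V$. The \emph{killed walk} on $F$ moves as follows. At a vertex $x$ it dies with probability $\kappa(x)/(\kappa(x)+\deg_F(x))$, and otherwise it crosses a uniformly random edge at $x$.

Let $A_F$ be the Laplacian of $F$ plus $\diag(\kappa)$, so that
\[
f\tp A_Ff=\sum_{xy\in E(F)}(f(x)-f(y))^2+\sum_{x\in V}\kappa(x)f(x)^2\;.
\]
The \emph{resistance} of $x$ is
\begin{equation}\label{eq:res}
\rho_F(x)=A_F^{-1}(x,x)=\max_{f\ne0}\frac{f(x)^2}{f\tp A_Ff}\;.
\end{equation}

A \emph{$W$-trial} for a pair $u,v$ in $F$ starts a Poisson number, with mean $W$, of killed walks from $u$, and does the same from $v$. All choices are independent. The trial \emph{succeeds} if some walk from $u$ and some walk from $v$ have a common vertex.

\begin{lem}\label{lem:walks}
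Let $\rho,Z>0$ satisfy $\sum_x\kappa(x)\le Z$ and $1\le\rho Z\le n^2$. Let $F_1,\dots,F_{s+1}$ be multigraphs on $V$. Suppose that for each $i\le s$ there are distinct vertices $u_i,v_i$ such that:
\begin{enumerate}
\item[i.] $F_{i+1}$ contains $F_i$ together with an additional edge $u_iv_i$ (and possibly other edges).
\item[ii.] $\rho_{F_i}(u_i)\le\rho$ and $\rho_{F_i}(v_i)\le\rho$.
\end{enumerate}
Put $W=17\sqrt{h^3\rho Z}$. Then for all but at most $400h^2(1+\rho)Z$ indices $i\le s$, a $W$-trial for $u_i,v_i$ in $F_i$ succeeds with probability at least $1/4$.
\end{lem}

The idea is to watch the walk only at random moments, whose rate at $x$ is given by a measure $\mu$ of our choice. If we see too little of the walk from $u_i$, we add mass to $\mu$ at $u_i$, and this raises a certain potential only slightly. If we see enough of it, and it looks different from the walk from $v_i$, then the new edge lowers the potential. The potential is large whenever $\mu$ has much mass, so neither event can happen often.

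We first define the potential. Let $A=A_F$, let $\mu:V\to[0,\infty)$, and put
\[
M=\diag(\mu)\;,\qquad \Gamma=(A+M)^{-1}\;,\qquad R=\Gamma M\;.
\]
The entries of $\Gamma$ are nonnegative, since $A+M$ is strictly diagonally dominant with positive diagonal and nonpositive off-diagonal entries. Choose a basis $\varphi_1,\dots,\varphi_n$ that is orthonormal for the form $A+M$ and orthogonal for the form $M$, and put $\lambda_j=\varphi_j\tp M\varphi_j\in[0,1)$. Then $\Gamma=\sum_j\varphi_j\varphi_j\tp$ and $R\varphi_j=\lambda_j\varphi_j$. Define
\[
\Phi(A,\mu)=\sum_je^{-h(1-\lambda_j)}\;,\qquad
Q=\sum_j\lambda_je^{-h(1-\lambda_j)}\varphi_j\varphi_j\tp\;.
\]
The same formula defines $\Phi(A,\mu)$ for any positive definite $A$. We write $\mathbf 1_u$ for the indicator vector of $u$.

\begin{clm}\label{clm:steps}
Let $\delta=1/(2h\rho)$ and suppose that $\rho_F(u),\rho_F(v)\le\rho$. Put $b=\mathbf 1_u-\mathbf 1_v$.
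\begin{enumerate}
\item[i.] If $A'\succeq A$ then $\Phi(A',\mu)\le\Phi(A,\mu)$.
\item[ii.] If $0<\gamma\le\delta$ then $\Phi(A+\gamma bb\tp,\mu)\le\Phi(A,\mu)-\frac{h\gamma}{4}\,b\tp Qb$.
\item[iii.] $\Phi(A,\mu+\delta\mathbf 1_u)\le\Phi(A,\mu)+2h\delta\big(Q(u,u)+\rho e^{-h/2}\big)$.
\end{enumerate}
\end{clm}

\begin{proof}
The Golden--Thompson inequality~\cite{Golden,Thompson} states that $\tr e^{S+S'}\le\tr(e^Se^{S'})$ for real symmetric matrices $S,S'$. If $h\|y\|^2\le1$ then $e^{-hyy\tp}\preceq I-\frac h2yy\tp$ and $e^{hyy\tp}\preceq I+2hyy\tp$. Hence, for such $y$,
\begin{equation}\label{eq:GT}
\tr e^{S-hyy\tp}\le\tr e^S-\tfrac h2\,y\tp e^Sy\;,\qquad
\tr e^{S+hyy\tp}\le\tr e^S+2h\,y\tp e^Sy\;.
\end{equation}
Note also that $\Gamma\preceq A^{-1}$. Thus $\Gamma(u,u),\Gamma(v,v)\le\rho$, and $b\tp\Gamma b\le2\rho$ because $\Gamma(u,v)\ge0$.

The symmetric matrix $X=M^{1/2}\Gamma M^{1/2}$ has the same spectrum as $R$, so $\Phi=\tr e^{-h(I-X)}$. Increasing $A$ decreases $X$ in the semidefinite order, and therefore does not increase any of its eigenvalues. This proves item~(i).

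For item~(ii), the Sherman--Morrison formula shows that adding $\gamma bb\tp$ to $A$ replaces $X$ by $X-yy\tp$, where
\[
y=\sqrt{\gamma'}\,M^{1/2}\Gamma b\;,\qquad \gamma'=\frac{\gamma}{1+\gamma\, b\tp\Gamma b}\in[\gamma/2,\gamma]\;.
\]
Since $\Gamma M\Gamma\preceq\Gamma$, we have $h\|y\|^2\le2h\gamma\rho\le1$. The vectors $M^{1/2}\varphi_j$ are pairwise orthogonal, have squared norms $\lambda_j$, and satisfy $XM^{1/2}\varphi_j=\lambda_jM^{1/2}\varphi_j$. As $\Gamma b=\sum_j(\varphi_j\tp b)\varphi_j$, we get $y\tp e^{-h(I-X)}y=\gamma'\,b\tp Qb$. The first inequality in~\eqref{eq:GT} now gives item~(ii).

For item~(iii) we use the matrix $Y=A^{1/2}\Gamma A^{1/2}$ instead. Since $\Gamma A=I-R$, the vectors $A^{1/2}\varphi_j$ are eigenvectors of $Y$ with eigenvalues $1-\lambda_j$. They are pairwise orthogonal and have squared norms $1-\lambda_j$. In particular $\Phi=\tr e^{-hY}$. Adding $\delta$ to $\mu(u)$ replaces $Y$ by $Y-yy\tp$, where now
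\[
y=\sqrt{\delta'}\,A^{1/2}\Gamma\mathbf 1_u\;,\qquad \delta'=\frac{\delta}{1+\delta\,\Gamma(u,u)}\le\delta\;.
\]
Since $\Gamma A\Gamma\preceq\Gamma$, we have $h\|y\|^2\le h\delta\rho\le1$. Moreover,
\[
y\tp e^{-hY}y\le\delta\sum_j(1-\lambda_j)e^{-h(1-\lambda_j)}\varphi_j(u)^2\le\delta\big(Q(u,u)+e^{-h/2}\,\Gamma(u,u)\big)\;,
\]
where the two summands on the right account for the terms with $\lambda_j\ge1/2$ and $\lambda_j<1/2$, respectively. The second inequality in~\eqref{eq:GT} gives item~(iii).
\end{proof}

The next claim gives the probabilistic meaning of $Q$.

\begin{clm}\label{clm:birthday}
Suppose that every nonzero value of $\mu$ is at least $\delta$. Suppose also that $Q(u,u)\ge\eta>0$ and $b\tp Qb\le\eta/4$, where $b=\mathbf 1_u-\mathbf 1_v$. If $W^2\ge4/(\delta\eta)$, then a $W$-trial for $u,v$ in $F$ succeeds with probability at least $1/4$.
\end{clm}

\begin{proof}
Modify the killed walk as follows. At $x$, with probability $\mu(x)/(\mu(x)+\kappa(x)+\deg_F(x))$ it \emph{rings} and stays at $x$, and otherwise it behaves as before. Erasing the rings gives back the killed walk, so we may use the modified walks in the trial.

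Let $f(y)$ be the probability that the walk from $y$ rings at least once and that its first ring is at $x$. Conditioning on the first step gives $(A+M)f=\mu(x)\mathbf 1_x$, that is, $f(y)=R(y,x)$. By the Markov property, the $j$-th ring is at $x$ with probability $R^j(y,x)$.

For each walk draw an independent Poisson variable $J$ with mean $h/2$. Define the \emph{sample} of the walk to be the location of its $(J+1)$-st ring, if there is one. Put
\[
\Psi=e^{-\frac h2(I-R)}\,\Gamma=\sum_je^{-\frac h2(1-\lambda_j)}\varphi_j\varphi_j\tp\;,
\]
and let $\psi_y$ be row $y$ of this nonnegative symmetric matrix. The sample of a walk from $y$ equals $x$ with probability $(\Psi M)(y,x)=\psi_y(x)\mu(x)$.

We have $Q=\Psi M\Psi$. So in the norm $\|f\|_\mu^2=\sum_x\mu(x)f(x)^2$, our assumptions say that $\|\psi_u\|_\mu\ge\sqrt\eta$ and $\|\psi_u-\psi_v\|_\mu\le\sqrt\eta/2$. By the triangle inequality, $\|\min(\psi_u,\psi_v)\|_\mu\ge\sqrt\eta/2$. Hence $\pi(x)=\mu(x)\min(\psi_u(x),\psi_v(x))$ satisfies
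\[
\sum_x\pi(x)^2\ge\delta\,\|\min(\psi_u,\psi_v)\|_\mu^2\ge\delta\eta/4\ge W^{-2}\;.
\]
It follows that $\sum_x\min(1,W\pi(x))^2\ge1$.

For each $x$, count the walks from $u$ whose sample is $x$, and likewise the walks from $v$. These $2n$ counts are independent Poisson variables, and both counts at $x$ have mean at least $W\pi(x)$. Using $1-e^{-z}\ge(1-1/e)\min(1,z)$ for $z\ge0$, we see that the trial fails with probability at most
\[
\prod_x\Big(1-\big(1-e^{-W\pi(x)}\big)^2\Big)\le e^{-(1-1/e)^2}<\frac34\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walks}]
Put $\delta=1/(2h\rho)$, $\gamma=\min(1,\delta)$ and $\eta=1/(36h^2Z)$. Then $W^2\ge288h^3\rho Z=4/(\delta\eta)$. Also $\rho e^{-h/2}\le\eta$, because $e^{h/2}\ge n^5\ge36h^2\rho Z$.

Start with the graph $F_1$ and with $\mu=0$, so that $\Phi=ne^{-h}\le1/6$. For $i=1,\dots,s$, compute $Q$ from $F_i$ and the current $\mu$, put $b=\mathbf 1_{u_i}-\mathbf 1_{v_i}$, and classify $i$ as follows before passing to $F_{i+1}$.
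\begin{itemize}
\item If $Q(u_i,u_i)<\eta$, call $i$ a \emph{mass step} and add $\delta$ to $\mu(u_i)$. By Claim~\ref{clm:steps}(iii), this increases $\Phi$ by at most $4h\delta\eta$.
\item If $Q(u_i,u_i)\ge\eta$ and $b\tp Qb>\eta/4$, call $i$ an \emph{edge step}. We have $A_{F_{i+1}}\succeq A_{F_i}+\gamma bb\tp$. By Claim~\ref{clm:steps}(i) and~(ii), passing to $F_{i+1}$ decreases $\Phi$ by at least $h\gamma\eta/16$.
\item Otherwise, Claim~\ref{clm:birthday} shows that the trial for $i$ succeeds with probability at least $1/4$.
\end{itemize}
By Claim~\ref{clm:steps}(i), passing to the next graph never increases $\Phi$. So, writing $\mu(V)$ for the current total mass, the initial value of $\Phi$ plus all its increases so far is at most $1/6+4h\eta\,\mu(V)$.

We claim that $\mu(V)<hZ$ throughout. Otherwise, consider the first moment at which $\mu(V)\ge hZ$. Since $\rho Z\ge1$ we have $\delta\le hZ/2$, and so $\mu(V)\le3hZ/2$. Therefore $\Phi\le1/6+6h^2Z\eta=1/3$. On the other hand, testing with the all-ones vector $\mathbf 1$ gives
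\[
\max_j\lambda_j\ge\frac{\mathbf 1\tp M\mathbf 1}{\mathbf 1\tp(A+M)\mathbf 1}\ge\frac{\mu(V)}{\mu(V)+Z}\ge1-\frac1h\;.
\]
Hence $\Phi\ge1/e>1/3$, a contradiction.

It follows that there are at most $hZ/\delta=2h^2\rho Z$ mass steps, and that the initial value of $\Phi$ plus all its increases is at most $1/3$. Since $\Phi$ is positive, the number of edge steps is at most
\[
\frac{16}{3h\gamma\eta}=\frac{192hZ}{\gamma}\le192hZ(1+2h\rho)\;.
\]
The two counts add up to at most $400h^2(1+\rho)Z$.
\end{proof}

\subsection{Shortcuts}

Lemma~\ref{lem:walks} is weak when the resistances are large, as they are on long paths. We now add edges that reduce them.

Let $d=2m/n\ge1$ be the average degree. The \emph{volume} of a vertex is $\omega(x)=1+\deg_G(x)/d$, and the volume of a set is the sum of the volumes of its vertices. Thus $V$ has volume $2n$, and reading the degree and the entire list of $x$ takes at most $d\,\omega(x)$ queries.

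Fix an integer $1\le\ell\le\log n$ and a real $1<\sigma\le n/\log n$, and put $K=\sigma^{1/\ell}$. Give each vertex an independent uniform label $\alpha(x)\in[0,1]$, and let
\[
V_j=\{x:\alpha(x)\le\omega(x)K^{-j}\}\qquad(0\le j\le\ell)\;.
\]
Then $V=V_0\supseteq\dots\supseteq V_\ell$. The \emph{level} $\lev(x)$ is the largest $j$ with $x\in V_j$. It can be determined with one degree query.

Let $B_t(x,r)$ be the set of vertices at distance at most $r$ from $x$ in $G_t$, where distances count edges and ignore weights. Let $\cR$ be the set of powers of two in $[1,2n)$, so that $|\cR|\le h$. If $x$ has level $j<\ell$, call a ball around $x$ \emph{free} if it is disjoint from $V_{j+1}$. Let $C_t(x)$ be the set of vertices $y\neq x$ of level $j$ that lie in some free ball $B_s(x,r)$ with $s\le t$ and $r\in\cR$. If $x$ has level $\ell$, let $C_t(x)=\emptyset$.

A pair $xy$ is a \emph{shortcut at time $t$} if $y\in C_t(x)$ and $x\in C_t(y)$. Let $G_t^+$ be the multigraph obtained from $G_t$ by adding one new edge for each shortcut at time $t$. Two properties are immediate from the definition:
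\begin{itemize}
\item $G_t^+$ and $G_t$ have the same components.
\item $G_{t+1}^+$ contains $G_t^+$ together with the additional edge $e_{t+1}$.
\end{itemize}

\begin{lem}\label{lem:hops}
Let $\beta=204\log n$. Fix any labels, any $t$, and any $0\le j\le\ell$. If the component of $x$ in $G_t$ meets $V_j$, then $G_t^+$ contains a path with at most $\beta^j$ edges from $x$ to a vertex of $V_j$ that is nearest to $x$ in $G_t$.
\end{lem}

\begin{proof}
All distances are taken in $G_t$, and we write $d_i(y)=\dist(y,V_i)$. We use induction on $j$, the case $j=0$ being trivial.

Fix a shortest path from $x$ to a nearest vertex $z\in V_j$. We advance along this path in a sequence of moves. Suppose that we are at $y\ne z$, and put $\Delta=\dist(y,z)=d_j(y)$. Let $i<j$ be the largest index with $d_i(y)\le17^{i-j}\Delta$. Such an index exists because $d_0(y)=0$. With $a=17^{i-j}\Delta$ we have
\[
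d_i(y)\le a\;,\qquad d_{i+1}(y)\ge17a\;.
\]
We move to the vertex $y'$ that lies $\lceil a\rceil$ steps further along the path, and call this a move of type $i$.

We claim that $y$ and $y'$ are joined in $G_t^+$ by a path with at most $3\beta^i$ edges. If $a\le1$ then they are adjacent. Otherwise $\dist(y,y')\le2a$, and so $d_i(y')\le3a$. By induction, $y$ and $y'$ reach nearest vertices $p,p'\in V_i$ using at most $\beta^i$ edges each. Note that
\[
\dist(y,p)\le a\;,\qquad\dist(y,p')\le5a\;,\qquad\dist(p,p')\le6a\;.
\]
If $p=p'$ we are done. If not, let $r\in\cR$ be the least power of two that is at least $\dist(p,p')$, so that $r<12a$. Every vertex of $B_t(p,r)\cup B_t(p',r)$ is at distance less than $17a$ from $y$, and is therefore outside $V_{i+1}$. So $p$ and $p'$ both have level $i$, both balls are free, and $pp'$ is a shortcut. This proves the claim.

A move of type $i$ multiplies $\Delta$ by at most $1-17^{i-j}$, and $1\le\Delta<n$ before every move. Hence there are at most $1+17^{j-i}\ln n\le2\cdot17^{j-i}\log n$ moves of type $i$. The total number of edges used is at most
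\[
\sum_{i<j}6\log n\cdot17^{j-i}\beta^i\le6\log n\cdot\frac{34}{\beta}\cdot\beta^j=\beta^j\;.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:typical}
With probability at least $1-n^{-3}$, the labels satisfy the following for all $t$.
\begin{enumerate}
\item[i.] Every component of $G_t$ of volume at least $h\sigma$ meets $V_\ell$.
\item[ii.] $\sum_xK^{\lev(x)}\le24\ell n$.
\item[iii.] For every $x$ we have $|C_t(x)|\le h^2K$, and an algorithm that is given $e_{t+1}$ can compute $C_t(x)$ with at most $2h^2dK^{\lev(x)+1}$ queries.
\end{enumerate}
\end{lem}

We call such labels \emph{typical}.

\begin{proof}
A fixed set $S$ of volume at least $hK^j$ avoids $V_j$ with probability
\begin{equation}\label{eq:hit}
\prod_{x\in S}\big(1-\min(1,\omega(x)K^{-j})\big)\le e^{-h}\le n^{-10}\;.
\end{equation}
Fewer than $2n$ vertex sets occur as components of $G_0,\dots,G_m$. So item~(i) fails with probability at most $2n^{-9}$.

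The expectation of $|V_j|$ is at most $2n/K^j$. By the Chernoff bound, $|V_j|>12n/K^j$ with probability at most $2^{-12n/K^j}\le n^{-12}$. If this happens for no $j$, then the sum in item~(ii) is at most $\sum_jK^j|V_j|\le12(\ell+1)n\le24\ell n$.

For item~(iii), fix $x$ and $r\in\cR$. The \emph{arrival time} $s(y)$ of a vertex $y\in B_m(x,r)$ is the least $s$ with $y\in B_s(x,r)$. Order these vertices lexicographically by the key
\[
\big(s(y),\ \dist_{G_{s(y)}}(x,y),\ y\big)\;.
\]
This order does not depend on the labels, and every ball $B_s(x,r)$ is a prefix of it.

Fix also $j<\ell$. We claim that, except with probability $2n^{-10}$, every prefix that avoids $V_{j+1}$ has volume less than $hK^{j+1}$ and contains at most $hK$ vertices of $V_j$. The first part is~\eqref{eq:hit}, applied to the shortest prefix of volume at least $hK^{j+1}$. For the second part, condition on $V_j$. Its vertices belong to $V_{j+1}$ independently, each with probability at least $1/K$. So the first $\lceil hK\rceil$ of them all avoid $V_{j+1}$ with probability at most $e^{-h}$.

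There are at most $nh\ell$ triples $(x,r,j)$, so all the failure probabilities above add up to less than $n^{-3}$. Suppose that no failure occurs, and let $j=\lev(x)<\ell$. For each $r$ the free balls around $x$ are nested, and hence $|C_t(x)|\le|\cR|\cdot hK\le h^2K$.

It remains to compute, for each $r$, the largest free ball $B_s(x,r)$ with $s\le t$. We enumerate $B_t(x,r)$ in the above order, starting with $x$ and reading the list of each vertex as it appears. This is possible for the following reason. If $y$ is the next vertex, then all other vertices of a shortest path from $x$ to $y$ in $G_{s(y)}$ precede $y$. So in the subgraph of $G_t$ read so far, $y$ has its true key, while no vertex has a key smaller than its true one. Thus $y$ is the unlisted vertex of least key in this subgraph. (We represent an arrival time $s$ by the edge $e_s$, which suffices for comparing keys.)

We stop when $B_t(x,r)$ is exhausted, in which case it is free, or when the next vertex $z$ belongs to $V_{j+1}$. In the latter case we do not read the list of $z$, and the desired ball consists of the vertices that arrive strictly before time $s(z)$. The lists that we read belong to a prefix avoiding $V_{j+1}$. So we make at most $dhK^{j+1}+1$ queries for each of the at most $h$ values of $r$.
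\end{proof}

\subsection{The algorithm}

The algorithm has two parameters, a real $1\le k\le m$ and an integer $1\le\ell\le\log n$. Put
\[
\sigma=10^5h^2\ell\,n/k\;.
\]
If $\sigma>n/\log n$ then $k$ is polylogarithmic, and we simply read the whole graph. Otherwise there are two regimes.

If $1<\sigma\le n/\log n$ we use shortcuts. We put $K=\sigma^{1/\ell}$, $H=\beta^\ell$, $D=\lceil h^2K\rceil$, and
\[
\kappa(x)=\frac{\omega(x)+K^{\lev(x)}}{\sigma H}\;,\qquad\rho=2H\;,\qquad Z=\frac{26\ell n}{\sigma H}\;,\qquad\tau=1+8h^4dK^2\sigma H\;.
\]
If $\sigma\le1$ we need no shortcuts. We put $G_t^+=G_t$ and $D=0$, regard the labels as always typical, and put
\[
\kappa(x)=\frac{\omega(x)}{\sigma}\;,\qquad\rho=\sigma\;,\qquad Z=\frac{2n}{\sigma}\;,\qquad\tau=1+2d\sigma\;.
\]
In both regimes $1\le\rho Z\le n^2$, and $\sum_x\kappa(x)\le Z$ for typical labels. We let $W=17\sqrt{h^3\rho Z}$.

We simulate a step of the killed walk on $G_t^+$ as follows. A vertex $x$ has $\deg_G(x)$ \emph{edge slots} and $D$ \emph{shortcut slots}, each of weight $1$, and one \emph{death slot} of weight $\kappa(x)$. We pick a slot with probability proportional to its weight.
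\begin{itemize}
\item On the $i$-th edge slot, query the $i$-th edge of $x$. If it belongs to $G_t$, cross it and query the degree of the new vertex.
\item On the $i$-th shortcut slot, compute $C_t(x)$. If it has an $i$-th element $y$, compute $C_t(y)$, and move to $y$ if $x\in C_t(y)$.
\item On the death slot, stop.
\end{itemize}
In all other cases the walk stays at $x$.

\begin{clm}\label{clm:sim}
For typical labels, the simulated walk, with its idle steps erased, is distributed as the killed walk on $G_t^+$. Its expected number of queries is at most $\tau$.
\end{clm}

\begin{proof}
By Lemma~\ref{lem:typical}(iii) there are enough shortcut slots, so every edge of $G_t^+$ at $x$ corresponds to exactly one slot. This gives the first assertion.

Let $c(x)$ be the sum, over the slots of $x$, of the number of queries that the slot causes. In the regime with shortcuts, Lemma~\ref{lem:typical}(iii) and the bound $D\le2h^2K$ give
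\[
c(x)\le2\deg_G(x)+D\cdot4h^2dK^{\lev(x)+1}\le8h^4dK^2\big(\omega(x)+K^{\lev(x)}\big)=(\tau-1)\kappa(x)\;.
\]
In the other regime $c(x)\le2d\,\omega(x)=(\tau-1)\kappa(x)$ as well. So in each step, given the past, the expected number of queries is at most $\tau-1$ times the probability of dying in that step. The walk dies only once, so the expected total is at most $\tau-1$. One more query finds the degree of the starting vertex.
\end{proof}

\begin{algorithm}
\caption{{\bf (Kruskal's rule by random walks)}}\label{alg:main}
\textbf{Input:} $n,m$, the parameters $k,\ell$, and query access to $G$.

\textbf{Queried edge:} $e_{t+1}=uv$.
\begin{enumerate}
\item If $\sigma>n/\log n$, read all of $G$ and answer correctly.
\item If $\sigma>1$, perform a BFS in $G_t$ from $u$ and another from $v$. Stop each of them once the vertices that it has reached have volume at least $h\sigma$. If either search exhausts its component before that, answer according to Fact~\ref{fact:kruskal}.
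\item Repeat $\lceil2h\rceil$ times: simulate a $W$-trial for $u,v$ in $G_t^+$, aborting it if it needs more than $16W\tau$ queries. If the trial succeeds, answer NO. (Each label is drawn when it is first needed, and is kept for all the trials.)
\item Answer UNDECIDED.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Whatever the labels are, a simulated walk never leaves its component of $G_t$. So by Fact~\ref{fact:kruskal}, Algorithm~\ref{alg:main} never gives a wrong answer.

We next count the undecided edges, assuming that $\sigma\le n/\log n$. Fix typical labels, and let $e_{t+1}=uv$ be an edge that reaches step~3. We claim that $u$ has resistance at most $\rho$ in $G_t^+$; the same then holds for $v$. If $\sigma\le1$, this follows from~\eqref{eq:res} because $\kappa(u)\ge1/\sigma$. If $\sigma>1$, then the component of $u$ has volume at least $h\sigma$. By Lemmas~\ref{lem:typical}(i) and~\ref{lem:hops}, $G_t^+$ contains a path with at most $H$ edges from $u$ to some $z\in V_\ell$, and $\kappa(z)\ge K^\ell/(\sigma H)=1/H$. Write $f(u)$ as $f(z)$ plus the differences of $f$ along this path. The Cauchy--Schwarz inequality gives
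\[
f(u)^2\le\Big(H+\frac1{\kappa(z)}\Big)\,f\tp A_{G_t^+}f\le2H\cdot f\tp A_{G_t^+}f\;,
\]
as claimed.

We may therefore apply Lemma~\ref{lem:walks} to the edges $e_{t+1}$ that reach step~3, in increasing order, with the corresponding graphs $G_t^+$ and with $G_m^+$ as the last graph. The number of exceptional edges is at most $400h^2(1+\rho)Z$. In both regimes $(1+\rho)Z\le104\ell n/\sigma$, so this number is at most $k/2$ by the choice of $\sigma$.

For any other edge, a trial that is not subject to the query limit succeeds with probability at least $1/4$. By Claim~\ref{clm:sim} its expected number of queries is at most $2W\tau$, so it exceeds the limit with probability at most $1/8$. Hence the edge remains undecided with probability at most $(7/8)^{2h}\le n^{-3}$. Allowing also for atypical labels, the expected number of undecided edges is at most $k/2+2mn^{-3}\le k$.

Finally, we count queries. If $\sigma\le1$ then $W=\tO(\sqrt n)$ and $\tau=\tO(m/k)$, so the algorithm makes $\tO(m\sqrt n/k)$ queries. If $1<\sigma\le n/\log n$ then $W=\tO(\sqrt k)$ and $\tau=\tO(K^2Hm/k)$, and step~2 makes $O(dh\sigma)=\tO(m/k)$ queries. Since $K^2=\tO((n/k)^{2/\ell})$, the total is
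\begin{equation}\label{eq:q}
\tO\Big(\frac m{\sqrt k}\cdot\Big(\frac nk\Big)^{2/\ell}\cdot(204\log n)^\ell\Big)\;.
\end{equation}
The same bound holds if $\sigma>n/\log n$, since then $k$ is polylogarithmic and the algorithm makes $O(m)$ queries.

With $\ell=4$, the bound is $\tO(m\sqrt n/k)$ in all cases. If $k\le n$ then $\sigma>1$, so~\eqref{eq:q} applies. The second assertion of the theorem follows by taking $\ell=\max\big\{1,\big\lceil\sqrt{\log(n/k)/\log\log n}\,\big\rceil\big\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $k_i=m/2^i$ for $0\le i\le\lfloor\log m\rfloor$. Run Algorithm~\ref{alg:main} with $\ell=4$ and $k=k_0,k_1,\dots$ until it answers YES or NO. If it never does, read the whole graph. The answer is always correct.

The expected number of edges that reach run $i$ is at most $2k_i$, and each of them uses $\tO(m\sqrt n/k_i)$ queries in that run. The expected number of edges for which the whole graph is read is at most $2$. So the expected number of queries, summed over all $m$ edges, is at most
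\[
\sum_i2k_i\cdot\tO\big(m\sqrt n/k_i\big)+O(m)=\tO(m\sqrt n)\;.\qedhere
\]
\end{proof}

\section{Lower bound}\label{sec:lower}

We now prove the second item of Theorem~\ref{thm:informal}. It leaves a gap of a polylogarithmic factor in Theorem~\ref{thm:exact}, and the additional subpolynomial factor in Theorem~\ref{thm:tradeoff}. We do not know whether the latter factor is necessary.

\begin{thm}\label{thm:lower}
Let $n,d,k$ be integers with $1\le d,k\le n/1000$. Each of the following holds, for a suitable $m=\Theta(nd)$, even for algorithms designed only for connected simple graphs with $n$ vertices, $m$ edges, maximum degree at most $d+2$ and weights in $\{1,2,3\}$.
\begin{enumerate}
\item[i.] Every $(k,q)$-local MST algorithm has $q=\Omega(m/\sqrt k)$.
\item[ii.] Every exact local MST algorithm has average query complexity $\Omega(\sqrt n)$ on some such graph.
\end{enumerate}
\end{thm}

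As in~\cite{GR02,LRR14}, the proof rests on the difficulty of finding a cycle in a random $3$-regular graph. We take such a graph on $\Theta(k)$ vertices and hide each of its edges among $\Theta(m/k)$ others.

\subsection{A hidden random regular graph}

Put $N=2k$, $a=\lfloor(n-1)/(12N)\rfloor$ and $b=ad$. Then $a\ge30$ and $3Na\ge n/10\ge d$. Take disjoint vertex sets $U,U',P,P'$ of size $3Na$ each. At least one vertex is left over. Split each of $U$ and $U'$ into $N$ \emph{blocks} of size $3a$, and split each block into three \emph{groups} of size $a$, colored $1,2,3$. Start with the following fixed edges:
\begin{itemize}
\item A path through each block, with edges of weight $1$.
\item A simple $d$-regular bipartite graph between $U$ and $P$, and another between $U'$ and $P'$, with edges of weight $3$. We call these edges \emph{candidates}. Each group is incident with $b$ candidates.
\item A path through $P$, then the leftover vertices, and then $P'$, with edges of weight $3$.
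\end{itemize}

Now make the following independent random choices. In each group, \emph{mark} a uniformly random candidate. For each color, choose a uniformly random perfect matching between the $N$ groups of that color in $U$ and those in $U'$.

Suppose that two matched groups have marked candidates $xp$ and $x'p'$, where $x\in U$ and $x'\in U'$. Replace these two edges by an edge $xx'$ of weight $2$, which we call a \emph{link}, and an edge $pp'$ of weight $3$. The new edges take the places of the old ones in the incidence lists. Let $\mathbf G$ be the random multigraph obtained by doing this for all matched pairs.

\begin{lem}\label{lem:construction}
The multigraph $\mathbf G$ is connected, has maximum degree at most $d+2$, and has a fixed number $m=\Theta(nd)=\Theta(Nb)$ of edges. It is simple with probability at least $49/50$. More than $N$ of its $3N$ links lie outside its MST.
\end{lem}

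\begin{proof}
The replacements do not change any degree, and every block keeps a candidate leading to the long path. This gives the first assertion. The MST contains all the edges of weight $1$, and there are $2N$ blocks. So it contains at most $2N-1$ links.

Parallel edges can arise only when two of the edges $pp'$ coincide. A vertex of $P$ lies on $d/b=1/a$ marked candidates in expectation. Hence the expected number of ordered pairs of distinct groups in $U$ whose marked candidates share a vertex is at most $|P|/a^2=3N/a$. The same holds for $U'$. A given ordered pair of distinct groups in $U$ is matched to a given ordered pair in $U'$ with probability at most $1/(N(N-1))\le2/N^2$. By independence, a coincidence has probability at most $(3N/a)^2\cdot2/N^2=18/a^2\le1/50$.
\end{proof}

\subsection{Lower bound proof}

We say that an execution on a link $e$ \emph{finds a cycle} if $e$ and the links returned by the queries contain a cycle, possibly of length two, after each block is contracted to a vertex.

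\begin{lem}\label{lem:nocycle}
Run any algorithm on $\mathbf G$ and a uniformly random link. The probability that it finds a cycle within its first $q_0=b\sqrt N/4000$ queries is at most $3/100$.
\end{lem}

\begin{proof}
Fix the coins of the algorithm and the group in $U$ that contains an endpoint of the given link. To \emph{reveal} a group means to disclose its partner in the matching and the marked candidates of both groups. After that, both groups and their link count as revealed. We start by revealing the group of the given link.

A query \emph{tests} a candidate if it addresses the position of that candidate in the list of either of its endpoints. It is a \emph{hit} if the candidate is marked and its group is unrevealed, and in this case we reveal the group. The answer to any other query is determined by the fixed edges and by what has been revealed.

Given the history, the marks of the unrevealed groups and the unrevealed parts of the matchings are still independent. Each such mark is uniform among the untested candidates of its group, and each matching is uniform on the unrevealed groups of its color.

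At most $2q_0/b$ hits occur in groups that have already received at least $b/2$ tests. A test in any other group is a hit with probability at most $2/b$. So the expected number of hits is at most $4q_0/b=\sqrt N/1000$. With probability at least $99/100$ there are at most $\sqrt N/10$ hits.

Just before the $i$-th hit, $i$ links have been revealed, and they touch at most $i$ blocks on each side. If $i\le\sqrt N/10$, then the partner of the group that is hit lies in one of these blocks with probability at most $i/(N-i)\le2i/N$. These probabilities add up to at most $1/50$. If this never happens, then each new link has an endpoint in a previously untouched block, so the revealed links form a forest on the blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $\mathbf G$ is simple and that an algorithm that never errs answers NO on a link $e$. We claim that it has found a cycle. If not, raise to $3$ the weight of every link other than $e$ that no query has returned. The execution does not change, and the new graph is a legal input. But the endpoints of $e$ are no longer joined by lighter edges, so $e$ belongs to the new MST. This is a contradiction. (If $\mathbf G$ is not simple, we run the algorithm anyway, and stop it if its behavior is undefined.)

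For item~(i), consider any simple outcome of $\mathbf G$. By Lemma~\ref{lem:construction}, a $(k,q)$-local MST algorithm answers NO on at least $N-k=N/2$ links in expectation. So on a random link of $\mathbf G$ it finds a cycle with probability at least $\frac{49}{50}\cdot\frac16>\frac3{100}$. By Lemma~\ref{lem:nocycle},
\[
q>q_0=\Omega\big(Nb/\sqrt N\big)=\Omega\big(m/\sqrt k\big)\;.
\]

For item~(ii), use the construction with $k=\lfloor n/1000\rfloor$. With probability at least $\frac{49}{50}\cdot\frac13$, the graph $\mathbf G$ is simple and the random link lies outside its MST. An exact algorithm must then find a cycle. By Lemma~\ref{lem:nocycle}, with probability at least $1/4$ the graph is simple and the algorithm makes more than $q_0$ queries. Hence, for some simple outcome of $\mathbf G$, the expected number of queries summed over the links is at least
\[
\tfrac14\cdot3N\cdot q_0=\Omega\big(Nb\sqrt N\big)=\Omega(m\sqrt n)\;.
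\]
Dividing by $m$ completes the proof.
\end{proof}

\end{document}
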